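# Deligne's conjecture on counting local systems, and a Lefschetz formula for isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the irreducible $\ell$-adic local systems of given rank and local monodromy on a curve over $\overline{\mathbb F}_q$. We prove that the number fixed by the $m$-th power of Frobenius is an integral combination of $m$-th powers of Weil integers, as Deligne conjectured. The rank, the characteristic and the ramification are arbitrary. For a liftable smooth projective variety of any dimension, we prove in every rank that the analogous number of isocrystals is a Lefschetz number of the Verschiebung on a rigid analytic moduli space.

## 1. Introduction

### 1.1. The problem

Let $X_1$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, of characteristic $p$. Let $S_1$ be a finite set of closed points and $U_1=X_1\setminus S_1$. A subscript $m$ denotes base change to $\mathbb F_{q^m}$, and no subscript denotes base change to $\overline{\mathbb F}_q$. Fix a prime $\ell\ne p$ and a rank $r\ge1$.

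For $s\in S$, let $R_s$ be an $r$-dimensional $\overline{\mathbb Q}_\ell$-representation of the inertia group $I_s$. Assume that the family $R=(R_s)$ is invariant, up to isomorphism, under the Frobenius endomorphism $\mathrm{Fr}$ of $X$. Let $E(R)$ be the set of isomorphism classes of irreducible rank $r$ local systems on $U$ with local monodromy $R$. Then $\mathrm{Fr}^*$ permutes $E(R)$. Put
$$N_m(R)=\#\{E\in E(R):\mathrm{Fr}^{m*}E\cong E\}.$$

A *Weil number* is an algebraic number whose conjugates all have absolute value $q^{w/2}$, for some $w\in\mathbb Z$. A *Lefschetz function* is a finite sum $m\mapsto\sum a_i\gamma_i^m$, where $a_i\in\mathbb Z$ and the $\gamma_i$ are Weil numbers that are algebraic integers.

Deligne [De2, 2.15 and 6.3] conjectured that $N_m(R)$ and $N_m(R)/|\mathrm{Pic}^0(X_m)|$ are Lefschetz functions. We follow the formulation in [Yu3, §1.1], where $R$ is assumed tame. Deligne also proposed an explanation [De2, 2.18]: the count should be the Lefschetz number of Frobenius pullback on an open subset of a $p$-adic de Rham moduli space. This proposal motivates the work of Oh and Shimizu [OS], which is our starting point.

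### 1.2. Previous results

The function $N_m(R)$ was known to be a Lefschetz function in rank one and in the following cases:

* $S=\emptyset$: Drinfeld [Dr] for $r=2$, and Yu [Yu1] for all $r$.
* Principal unipotent monodromy: Deligne–Flicker [DF] for $|S_1|\ge2$, and Flicker [Fl] for $r=2$, $|S_1|=1$.
* Tame semisimple monodromy in general position: Arinkin [De2, 3.5] in the split case, and Yu [Yu2] in the regular case.
* Tame monodromy with $r=2$ and $p\neq2$: Yu [Yu3], who also mentions that some special wild cases are accessible.

The $p$-adic explanation was known in rank one, by Deligne, Katsigianni [Ka] and Oh–Shimizu. Oh and Shimizu construct the moduli stack of isocrystals with its Verschiebung in every rank, and show that the irreducible fixed points are isolated. They count these points in rank one, on curves and abelian varieties.

### 1.3. New results

**Theorem A.** *Let $p$, $r$ and $R$ be arbitrary. In particular, $R$ may be wildly ramified.*

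1. *$N_m(R)$ is a Lefschetz function of $m\ge1$.*
2. *$N_m(R)/|\mathrm{Pic}^0(X_m)|$ is a Lefschetz function of $m\geq1$.*
3. *Assertion (1) remains true for any subset of $E(R)$ defined by finitely many conditions $\dim H^0(U,\rho_i(E)\otimes\mathcal G_i)=e_i$. Here $\rho_i$ is an algebraic representation of $\mathrm{GL}_r$, and $\mathcal G_i$ is a lisse sheaf on $U_1$, pure of weight $0$.*

Part (3) covers, for example, local systems with fixed determinant, and symplectic or orthogonal local systems.

For the second theorem, let $W=W(\mathbb F_q)$ and $K=W[1/p]$. Let $\mathcal Z$ be a smooth projective $W$-scheme with geometrically connected fibres, of any dimension. Let $Z$ be its special fibre and $F$ the $q$-Frobenius of $Z$. Let $N_m(Z,r)$ be the number of isomorphism classes of irreducible rank $r$ isocrystals $E$ on $Z$, with coefficients in $\overline K$, such that $F^{m*}E\cong E$. This is the number $N(Z_{\mathbb F_{q^m}},r)$ of [OS]. As recalled there, the theory of companions identifies it with the corresponding $\ell$-adic count.

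**Theorem B.** *Let $M_K$ be the moduli space of rank $r$ flat bundles on $\mathcal Z_K$. There is a quasi-compact open subspace $Y\subset M_K^{\rm an}$ on which $F^*$ induces an étale endomorphism $V$, preserving the reducible locus $Y'\subset Y$, such that*
$$N_m(Z,r)=\sum_i(-1)^i\,\mathrm{Tr}\big(V^{m*}\mid H^i(Y_{\mathbb C_p},Y'_{\mathbb C_p};\mathbb Q_\ell)\big)\qquad(m\ge1).$$
*In particular, $\exp\sum_m N_m(Z,r)t^m/m$ is a rational function.*

Some things are not proved here. Theorem A gives no closed formula, unlike the works in §1.2, and we do not address Deligne's prediction of $\sum a_i$ as an Euler characteristic. We do not compare the cohomology of $Y$ with that of $M_K$, which is part of his Conjecture 2.18. In dimension greater than one we do not show that the eigenvalues of $V$ are Weil numbers.

### 1.4. Method

The two proofs are independent. For Theorem A (§§2–6), we read off irreducibility and local monodromy from the sizes of the coefficients of global $L$-functions. These coefficients are Hecke eigenvalues. An integral polynomial in them approximates the projector onto the desired cusp forms, to any precision $O(q^{-Bm})$. Its trace over a bounded set of vector bundles is computed by the Grothendieck trace formula. Since the count is an integer, the resulting asymptotic expansion is exact.

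For Theorem B (§§7–8), we prove a fixed point formula for singular rigid spaces and apply it to a tube around the nilpotent cone.

## 2. Approximate Lefschetz functions

In §§2–6 we identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and write $Q=q^m$. "Pure" means pure for every such identification, and "$\iota$-pure" means pure for the chosen one. Implied constants never depend on $m$.

Call $f:\mathbb Z_{\ge1}\to\mathbb C$ *approximable* if for every $B$ there are finitely many integers $a_i$ and Weil numbers $\gamma_i$ with
$$f(m)=\sum a_i\gamma_i^m+O(Q^{-B}).$$
Approximable functions form a ring. Expanding geometric series shows that it contains $|\mathrm{GL}_n(\mathbb F_Q)|^{-1}$ and
$$|\mathrm{Pic}^0(X_m)|^{-1}=Q^{-g}\prod_{i=1}^{2g}(1-\alpha_i^{-m})^{-1},$$
where the $\alpha_i$ are the Frobenius eigenvalues on $H^1(X)$.

**Lemma 1.** *Let $f$ be approximable, with values in $D^{-1}\mathbb Z$ for some integer $D\geq 1$. Then $f$ agrees with a Lefschetz function for all large $m$. If $f(m)$ is the number of fixed points of the $m$-th power of a permutation, they agree for all $m\geq1$.*

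*Proof.* Write $f=L+o(1)$, where $L(m)=\sum a_i\gamma_i^m$, the $a_i$ are nonzero integers, and the $\gamma_i$ are distinct Weil numbers of absolute value at least $1$. Let $\sigma$ be the shift operator on sequences. Let $P\in\mathbb Z[T]$ be a separable polynomial whose roots are the conjugates of the $\gamma_i$.

The sequence $P(\sigma)f$ lies in $D^{-1}\mathbb Z$ and tends to $0$, so it is eventually zero. Thus, for large $m$, $f-L=\sum b_\beta\beta^m$, where $\beta$ runs over the roots of $P$. Applying $\prod_{\beta'\ne\beta}(\sigma-\beta')$ shows that $b_\beta\beta^m\to0$. Since $|\beta|\ge1$, we get $b_\beta=0$. Hence $f=L$ for large $m$.

Applying $\prod_{j\neq i}(\sigma-\gamma_j)$ to $f$ shows that a fixed nonzero multiple of $\gamma_i^m$ stays in a finitely generated $\mathbb Z$-module. So $\gamma_i$ is an algebraic integer.

An exponential sum is determined by its values at large $m$. Therefore $L$ is Galois invariant, and $L(m)\in\mathbb Z$ for every $m$. For each prime $\nu$ we have $L(m\nu)\equiv L(m)^\nu\equiv L(m)\pmod\nu$. Fixed point counts also satisfy $f(m\nu)\equiv f(m)\pmod \nu$. So in that case $f(m)\equiv L(m)$ modulo all large primes. ∎

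## 3. Automorphic forms

Let $\mathcal E\subset E(R)$ be a subset as in Theorem A(3), possibly all of $E(R)$. It is stable under $\mathrm{Fr}^*$. Let $N_m$ be its number of $\mathrm{Fr}^{m*}$-fixed points.

We may assume $S\neq\emptyset$, by adding a point with trivial monodromy. We may also assume that $E(R)$ has a periodic point, since otherwise $N_m=0$. Then each $R_s$ is quasi-unipotent, by Grothendieck's monodromy theorem.

Write $a(A)=\dim A-\dim A^{I}+\mathrm{Sw}(A)$ for the Artin conductor of a representation $A$ of an inertia group $I$. The divisor $\mathfrak n=\sum_s a(R_s)\,s$ is defined over $\mathbb F_q$.

Let $k_m$ be the function field of $X_m$ and $\mathbb A_m$ its adèle ring. Fix an idèle $\xi$ of $k_1$ of degree one. Let $K_1(\mathfrak n)$ be the group of integral adelic matrices in $\mathrm{GL}_r$ whose last row is $(0,\dots,0,1)$ modulo $\mathfrak n$. Put
$$\mathcal L_m=L^2\big(\mathrm{GL}_r(k_m)\backslash \mathrm{GL}_r(\mathbb A_m)/\xi^{\mathbb Z}K_1(\mathfrak n)\big).$$
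The double cosets classify pairs $b=(\mathcal V,\ \mathcal V\twoheadrightarrow\mathcal O_{\mathfrak n})$, with $\mathcal V$ a rank $r$ bundle on $X_m$, up to twisting by powers of $\xi$. We use the following known results.

**(a) Langlands correspondence** [La, VI.9, VII.5, VII.6]. Unitary cuspidal representations $\pi$ of $\mathrm{GL}_n(\mathbb A_m)$, unramified on $U_m$, correspond bijectively to irreducible rank $n$ lisse Weil sheaves $E_\pi$ on $U_m$ that are $\iota$-pure of weight $0$. The correspondence preserves conductors. Every irreducible lisse Weil sheaf has a twist that is pure of weight $0$.

**(b) Newvectors** [JPS]. An irreducible generic representation has a nonzero $K_1(\mathfrak n)$-fixed vector only if its conductor is at most $\mathfrak n$. If its conductor equals $\mathfrak n$, the fixed space is a line.

**(c) Spectral decomposition** [MW1, MW2]. The space $\mathcal L_m$ is a Hilbert direct integral of the $K_1(\mathfrak n)$-fixed spaces of representations unitarily induced from discrete representations of Levi subgroups. On each of them, the spherical Hecke operators at points of $U_m$ act through the Frobenius eigenvalues of a sheaf
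$$E=\bigoplus_i\bigoplus_{j=1}^{n_i}E_{\pi_i}\big(\tfrac{n_i+1}2-j\big),\qquad \pi_i\text{ unitary cuspidal}.\tag{3.1}$$
The cuspidal part is the part where $E$ is irreducible, and it has multiplicity one.

Call the parameter (3.1) *tempered* if all $n_i=1$. The induced representation is then irreducible [Bn] and generic, and its conductor is the sum of those of the $\pi_i$. By (a) and (b), tempered parameters of $\mathcal L_m$ belong to the set
$$\mathcal P=\left\{(m,E):\begin{array}{l}E\text{ a rank }r\text{ lisse Weil sheaf on }U_m,\ \iota\text{-pure of weight }0,\\ a(E|_{I_s})\le a(R_s)\text{ for all }s\in S\end{array}\right\}.$$

Let $\mathcal B$ be the stack over $\mathbb F_q$ of pairs $b$ with $\deg\mathcal V=0$ and $\mu_{\max}(\mathcal V)\le r(2g+\deg\mathfrak n)$. It is of finite type. Choosing a basis of the sections of a fixed large twist of $\mathcal V$ gives $\mathcal B=[H/\mathrm{GL}_n]$, with $H$ a quasi-projective $\mathbb F_q$-scheme.

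Let $\mathcal B_m$ be the set of isomorphism classes in $\mathcal B(\mathbb F_Q)$. Multiplication by its characteristic function is an orthogonal projector $\mathbf 1_{\mathcal B}$ on $\mathcal L_m$, of rank
$$|\mathcal B_m|=O(Q^{\dim H}).\tag{3.2}$$
Let $\Pi_m$ be the orthogonal projector of $\mathcal L_m$ onto the cusp forms belonging to those $\pi$ with $E_\pi|_U\in\mathcal E$.

**Lemma 2.** $\mathrm{Tr}(\mathbf 1_{\mathcal B}\Pi_m)=N_m$.

*Proof.* We first recall Harder's argument on supports. Suppose two consecutive Harder–Narasimhan slopes of $\mathcal V$ differ by more than $2g+\deg\mathfrak n$, and let $\mathcal V'$ be the corresponding step. Serre duality gives $H^1(\mathcal Hom(\mathcal V/\mathcal V',\mathcal V')(-\mathfrak n))=0$. The constant term along $\mathcal V'$ is an average over this group, so it equals the value of the function. Hence cusp forms vanish at $\mathcal V$. They therefore form a finite-dimensional space, and in degree zero they are supported in $\mathcal B_m$.

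A fixed point in $\mathcal E$ extends to a Weil sheaf on $U_m$, uniquely up to a twist $c^{\deg}$. Distinct twists are non-isomorphic, by geometric irreducibility. Exactly $r$ of them correspond to representations with central character trivial on $\xi$. By (a) and (b), the image of $\Pi_m$ has an orthonormal basis of $rN_m$ newforms $\varphi$.

If $\zeta^r=1$ and $\zeta\neq1$, then $\zeta^{\deg}\varphi$ belongs to a different representation, so it is orthogonal to $\varphi$. Thus
$$\langle\mathbf 1_{\mathcal B}\varphi,\varphi\rangle=\frac1r\sum_{\zeta^r=1}\langle\zeta^{\deg}\varphi,\varphi\rangle=\frac1r.$$
Summing over $\varphi$ proves the lemma. ∎

## 4. Test functions

Let $C_1$ be either $U_1$ or a closed point of $U_1$. Let $\rho$ be an algebraic representation of $\mathrm{GL}_r$, and let $\mathcal G$ be a lisse sheaf on $U_1$, pure of weight $0$. For any rank $r$ lisse Weil sheaf $E$ on $U_m$, put
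$$L(C_m,\rho(E)\otimes\mathcal G,t)=\prod_{y\in|C_m|}\det\big(1-t^{\deg y}\,\mathrm{Fr}_y\mid\rho(E)\otimes\mathcal G\big)^{-1},\tag{4.1}$$
with degrees taken over $\mathbb F_Q$. Each coefficient of this series is a function of the pair $(m,E)$.

A *test function* is an element of the ring generated over $\mathbb Z$ by $Q^{\pm1/2}$ and these coefficients, for all choices of $(C_1,\rho,\mathcal G)$. The coefficients of the inverse of (4.1) are also test functions.

**Proposition 3.** *For every test function $\tau$ there are spherical Hecke operators $T_m$ on $\mathcal L_m$, acting by $\tau(m,E)$ on the part with parameter $E$, such that $m\mapsto\mathrm{Tr}(\mathbf 1_{\mathcal B}T_m)$ is approximable.*

*Proof.* **Local expansion.** For $y\in|U_m|$ and a dominant coweight $\lambda$, let $T_{y,\lambda}$ be the operator that sums over modifications of type $\lambda$ at $y$. Put $Q_y=Q^{\deg y}$. The eigenvalue of $T_{y,\lambda}$ is
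$$\widehat T_{y,\lambda}(E)=Q_y^{\langle\lambda,\delta\rangle}P_\lambda(z;Q_y^{-1}).$$
Here $z$ lists the eigenvalues of $\mathrm{Fr}_y$ on $E$, $\delta$ is the half-sum of the positive roots, and $P_\lambda$ is the Hall–Littlewood polynomial. The $P_\lambda(z;u)$ form a $\mathbb Z[u]$-basis of the symmetric Laurent polynomials [Ma, III.2, V.3].

Expand the character of $\mathrm{Sym}^n(\rho\boxtimes\mathrm{std})$, a representation of $\mathrm{GL}_r\times\mathrm{GL}_{\mathrm{rk}\,\mathcal G}$, in this basis. The coefficient of $\widehat T_{y,\lambda}$ is a virtual character of $\mathbb G_m\times\mathrm{GL}_{\mathrm{rk}\,\mathcal G}$, independent of $y$ and $m$, evaluated at $(Q_y^{1/2},\mathrm{Fr}_y|\mathcal G)$. So the Euler factor at $y$ is
$$1+\sum_{j\in J}\varepsilon_j\,\mathrm{Tr}(\mathrm{Fr}_y\mid\mathcal G_j)\,\widehat T_{y,\lambda_j}(E)\,t^{n_j\deg y}.$$
Here $\varepsilon_j=\pm1$, $n_j\ge1$, and $\mathcal G_j$ is a pure lisse sheaf of integer weight on $U_1$. These data are independent of $y$ and $m$, and each value of $n_j$ occurs finitely often.

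**Global expansion.** Multiply out the Euler product. The coefficient of $t^k$ is a finite sum over tuples $(d_j)$ with $\sum n_jd_j=k$. For one such tuple, let $A$ be the $\mathbb F_q$-variety of tuples $x=(D_j)$ of pairwise disjoint reduced divisors supported in $C$, with $\deg D_j=d_j$. The corresponding term is the eigenvalue of
$$\sum_{x\in A(\mathbb F_Q)}\Big(\prod_j\prod_{y\in D_j}\varepsilon_j\mathrm{Tr}(\mathrm{Fr}_y\mid\mathcal G_j)\Big)T_x,\qquad T_x=\prod_j\prod_{y\in D_j}T_{y,\lambda_j}.$$

Descend $\boxtimes_j\mathcal G_j^{\boxtimes d_j}$ from ordered configurations to $A$, twisting by the sign character of $\mathfrak S_{d_j}$ whenever $\varepsilon_j=-1$. This gives a pure lisse sheaf $\mathcal K$ on $A$. A closed point $y$ contributes a cycle of sign $(-1)^{\deg y-1}$. Hence the scalar in parentheses equals $\mathrm{Tr}(\mathrm{Fr}_x\mid\mathcal K)$ times the constant sign $\prod\varepsilon_j^{d_j}$.

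Consequently every test function is realized by an integral combination, independent of $m$, of operators
$$T_m=\sum_{x=(x_1,\dots,x_k)\in(A_1\times\dots\times A_k)(\mathbb F_Q)}\mathrm{Tr}(\mathrm{Fr}_x\mid\mathcal K)\,T_{x_1}\cdots T_{x_k}.\tag{4.2}$$
Here the $A_i$ are configuration spaces as above, and $\mathcal K$ is a pure sheaf of integer weight on their product. Powers of $Q^{1/2}$ are absorbed in $\mathcal K$.

**The trace.** The trace of $\mathbf 1_{\mathcal B}T_m$ is the sum of the diagonal entries of $T_m$ over $b\in\mathcal B_m$. The modifications in (4.2) change the degree by a fixed integer $e$. The trace is zero unless $r\mid e$, so assume this.

Let $\mathcal F$ parametrize the following data:

* a point of $H$, with underlying pair $b$;
* a point $x\in\prod A_i$;
* a chain of modifications $b=b_0,b_1,\dots,b_k$ of types $x_1,\dots,x_k$;
* an isomorphism of $b_k$ with the twist of $b$ by $\xi^{e/r}$.

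Modifications of a given type form a locally closed subset of a relative Quot scheme. They take place away from $S$, so they carry the level structure along. Thus $\mathcal F$ is a separated $\mathbb F_q$-scheme of finite type, independent of $m$.

Each $b\in\mathcal B_m$ has $|\mathrm{GL}_n(\mathbb F_Q)|/|\mathrm{Aut}\,b|$ preimages in $H(\mathbb F_Q)$. The last isomorphism, if it exists, can be chosen in $|\mathrm{Aut}\,b|$ ways. Therefore
$$\mathrm{Tr}(\mathbf 1_{\mathcal B}T_m)=\frac{\sum_{w\in\mathcal F(\mathbb F_Q)}\mathrm{Tr}(\mathrm{Fr}_w\mid\mathcal K)}{|\mathrm{GL}_n(\mathbb F_Q)|}=\frac{\sum_i(-1)^i\mathrm{Tr}\big(\mathrm{Fr}^m\mid H^i_c(\mathcal F_{\overline{\mathbb F}_q},\mathcal K)\big)}{|\mathrm{GL}_n(\mathbb F_Q)|}.$$
The eigenvalues in the numerator are Weil numbers [De1, 3.3.1]. So this function is approximable. ∎

## 5. Detecting irreducibility and local monodromy

Call $\Sigma\subset\mathcal P$ *detectable* if some test function $\tau$ satisfies
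$$\tau=\mathbf 1_\Sigma+O(Q^{-1/2})\quad\text{uniformly on }\mathcal P.$$
Detectable sets form a Boolean algebra. Replacing $\tau$ by $3\tau^2-2\tau^3$ squares the error. So the error can be made $O(Q^{-B})$ for any $B$. Also, every test function is $O(Q^c)$ on $\mathcal P$ for some $c$, because there are $O(Q^k)$ effective divisors of degree $k$.

Let $j:U\to X$ be the inclusion, and put $h^i(\mathcal M)=\dim H^i(X,j_*\mathcal M)$.

**Lemma 4.** *Fix $\rho$ and $\mathcal G$ as in §4, and put $\mathcal M=\rho(E)\otimes\mathcal G$. For each integer $e$, the sets*
$$\{h^0(\mathcal M)=e\}\qquad\text{and}\qquad\{h^0(\mathcal M)=0,\ h^1(\mathcal M)=e\}$$
*are detectable.*

*Proof.* The slopes of $\mathcal M$ at the points of $S$ are bounded uniformly on $\mathcal P$. By the Grothendieck–Ogg–Shafarevich formula, the dimensions of the groups $H^i_c(U,\mathcal M)$ are at most a constant $\kappa$. Since $S\ne\emptyset$,
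$$L(t):=L(U_m,\mathcal M,t)=\frac{\det(1-t\,\mathrm{Fr}^m\mid H^1_c)}{\det(1-t\,\mathrm{Fr}^m\mid H^2_c)}.$$

By [De1, 1.8.1, 3.2.3, 3.4.1], the group $H^2_c$ has dimension $h^0(\mathcal M)$, and its eigenvalues have absolute value $Q$. Exactly $h^1(\mathcal M)$ eigenvalues on $H^1_c$ have absolute value $Q^{1/2}$. The others come from $\bigoplus_s\mathcal M^{I_s}$ and have absolute value at most $1$.

For the first set, take $h=h^0(\mathcal M)$ and $\sum c_kt^k=L(t/Q)^{-1}$. For the second, work on the set $\{h^0(\mathcal M)=0\}$, and take $h=h^1(\mathcal M)$ and $\sum c_kt^k=L(t/Q^{1/2})$. In both cases, coefficientwise in degrees at most $\kappa$,
$$\sum c_kt^k=\prod_{i=1}^h(1-u_it)+O(Q^{-1/2}),\qquad|u_i|=1.$$
So the $c_k$ are bounded, $|c_h|=1+O(Q^{-1/2})$, and $c_k=O(Q^{-1/2})$ for $h<k\le\kappa$.

Each $c_k$ is a test function. On $\mathcal P$, its complex conjugate is the test function $c_k^\vee$ defined in the same way from $\rho^\vee$ and $\mathcal G^\vee$. For $e\geq0$ we obtain
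$$\prod_{e<k\le\kappa}(1-c_kc_k^\vee)=\mathbf 1_{h\le e}+O(Q^{-1/2}).$$
Indeed, if $h\le e$, every factor is close to $1$. If $h>e$, the factor with $k=h$ is small and the others are bounded.

Taking differences detects $h=e$, which settles the first set. For the second, the resulting test function is $O(Q^c)$ outside $\{h^0(\mathcal M)=0\}$. Multiply it by a detector of $\{h^0(\mathcal M)=0\}$ with error $O(Q^{-c-1})$. ∎

The next lemma is related to the conductor inequalities of Bushnell–Henniart [BH].

**Lemma 5.** *Let $A$ and $B$ be quasi-unipotent representations of an inertia group $I$, of equal dimension. Then*
$$2a(A^\vee\otimes B)\ \ge\ a(A^\vee\otimes A)+a(B^\vee\otimes B),$$
*with equality if and only if $A\cong B$.*

*Proof.* For a subgroup $J\subset I$, extend $\langle A,B\rangle_J=\dim\mathrm{Hom}_J(A,B)$ bilinearly to formal differences. We have $\mathrm{Sw}(A)=\int_0^\infty(\dim A-\dim A^{I^u})\,du$. The forms below are symmetric, so the left side minus the right side equals
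$$\langle A-B,A-B\rangle_I+\int_0^\infty\langle A-B,A-B\rangle_{I^u}\,du.$$
For $u>0$ the group $I^u$ acts through a finite quotient, so the integrand is nonnegative.

Decompose $A$ into summands $\sigma\otimes J_n$, where $\sigma$ is irreducible with finite image and $J_n$ is the unipotent Jordan block of size $n$. Then
$$\langle\sigma\otimes J_n,\sigma'\otimes J_{n'}\rangle_I=\delta_{\sigma\sigma'}\min(n,n').$$
Let $A_{\sigma,k}$ count the summands $\sigma\otimes J_n$ of $A$ with $n\ge k$, and similarly for $B$. The first term equals $\sum_{\sigma,k}(A_{\sigma,k}-B_{\sigma,k})^2$. It is positive unless $A\cong B$. ∎

**Proposition 6.** *The set $\Sigma=\{(m,E)\in\mathcal P:E|_U\in\mathcal E\}$ is detectable.*

*Proof.* By Lemma 4, we may assume $\mathcal E=E(R)$. Choose a finite Frobenius orbit $\Omega\subset E(R)$, of size $d$. Extend one of its members to a pure sheaf of weight $0$ on $U_d$, and let $\mathcal G$ be the direct image on $U_1$. Geometrically, $\mathcal G$ is the sum of the members of $\Omega$. Its local monodromy is $R^{\oplus d}$.

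Sheaves in $\mathcal P$ are geometrically semisimple [De1, 3.4.1]. So $E|_U$ is irreducible exactly when $h^0(\mathcal End^0E)=0$, where $\mathcal End^0$ denotes trace-free endomorphisms. Among such $E$, membership in $\Omega$ is the condition $h^0(\mathcal G^\vee\otimes E)=1$. This is detectable by Lemma 4.

The other geometrically irreducible $E$ have $h^0(\mathcal G^\vee\otimes E)=0$. For them, writing $E_s=E|_{I_s}$, the Euler characteristic formula gives
$$h^1(\mathcal End^0E)=(r^2-1)(2g-2)+\sum_s a(E_s^\vee\otimes E_s),$$
$$h^1(\mathcal G^\vee\otimes E)=d\Big(r^2(2g-2)+\sum_s a(R_s^\vee\otimes E_s)\Big).$$
By Lemma 5, $E_s\cong R_s$ for all $s$ if and only if both sums equal $\sum_sa(R_s^\vee\otimes R_s)$. This prescribes the two values of $h^1$, so Lemma 4 applies. ∎

## 6. Proof of Theorem A

Test functions can be large on non-tempered parameters, so we remove those exactly. The use of a Hecke operator to kill part of the spectrum is in the spirit of Lindenstrauss–Venkatesh [LV]. Choose a closed point $C_1$ of $U_1$ and put
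$$\Delta(m,E)=\prod_{y\in|C_m|}\det\big(1-Q_y^{-1}\mathrm{Fr}_y\mid E\otimes E^\vee\big).$$
This is the value at $t=Q^{-1}$ of the polynomial $L(C_m,E\otimes E^\vee,t)^{-1}$, whose degree is independent of $m$. So $\Delta$ is a test function.

On $\mathcal P$ we have $\Delta=1+O(Q^{-1})$. If some $n_i>1$ in (3.1), two eigenvalues of $\mathrm{Fr}_y$ have ratio $Q_y$, and so $\Delta=0$.

Fix an integer $B\ge1$. By Proposition 6, choose a test function $\tau=\mathbf 1_\Sigma+O(Q^{-B})$ on $\mathcal P$. The test function
$$\tau\cdot\big(1-(1-\Delta)^B\big)$$
equals $\mathbf 1_\Sigma+O(Q^{-B})$ on the tempered parameters of $\mathcal L_m$, and vanishes on all the others. Let $T_m$ be the operators attached to it by Proposition 3.

Parameters in $\Sigma$ are irreducible, so they occur only in the cuspidal spectrum. By (c), the operator norm satisfies $\|T_m-\Pi_m\|=O(Q^{-B})$. Lemma 2 and (3.2) give
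$$N_m=\mathrm{Tr}(\mathbf 1_{\mathcal B}T_m)+O(Q^{\dim H-B}).$$
The scheme $H$ does not depend on $B$. Hence $N_m$ is approximable, and Lemma 1 proves (1) and (3).

For (2), let $J_m$ be the group of rank one local systems on $X$ fixed by $\mathrm{Fr}^{m*}$. By class field theory it is dual to $\mathrm{Pic}^0(X_m)$. It acts by tensor product on the fixed points in $E(R)$. Taking determinants shows that each stabilizer lies in $J_m[r]$, whose order divides $r^{2g}$. Therefore
$$N_m(R)/|\mathrm{Pic}^0(X_m)|\in r^{-2g}\mathbb Z.$$
This quotient is approximable, by §2. By Lemma 1 it equals a Lefschetz function $L(m)$ for large $m$. The Lefschetz functions $N_m(R)$ and $|\mathrm{Pic}^0(X_m)|L(m)$ then agree for large $m$, hence for all $m$. ∎

## 7. A rigid analytic fixed point formula

Let $Y$ be a quasi-compact separated rigid space over $\mathbb C_p$. We also view it as a compact Berkovich space, with interior $Y^\circ$. "Smooth" and "étale" have their rigid meaning.

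The $\ell$-adic cohomology of $Y$ is finite-dimensional [Be2]. Write $L(f,Y)$ for the alternating trace of an endomorphism $f$ on it. We use the Künneth formula and Poincaré duality of [Be1, §7]. The resulting Gysin maps are compatible with composition, transversal pullback and trace maps.

Call a fixed point $x\in Y(\mathbb C_p)$ *non-resonant* if no nonempty product of eigenvalues of $f^*$ on $\mathfrak m_x/\mathfrak m_x^2$, with repetitions allowed, equals $1$.

**Theorem 7.** *Let $f:Y\to Y$ be étale, with $f(Y)\subset Y^\circ$. If all fixed points are non-resonant, their number is finite and equals $L(f,Y)$.*

The space $Y$ may be singular. For smooth spaces compare Mieda [Mi], and for local terms on schemes compare Varshavsky [Va]. The cancellation along the boundary in Step 3 follows an idea of Pink [Pi].

*Proof.* The fixed locus has zero tangent spaces, so it is finite. It suffices to prove the equality in $\Lambda=\mathbb Z/\ell^n$ for every $n$. Steps 1 and 2 do not assume non-resonance.

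**Step 1: smooth spaces.** Suppose $Y$ is smooth. Since $f$ is étale, we may assume $Y$ has pure dimension $d$. Put
$$P=R\Gamma(Y,\Lambda),\qquad P'=R\Gamma_c(Y^\circ,\Lambda(d))[2d].$$
The complex $P$ is perfect. Cup product and integration give a pairing $P\otimes^LP'\to\Lambda$.

Pull back the class $[\Delta]$ of the diagonal of $Y^\circ$ along $f\times1:Y\times Y^\circ\to Y^\circ\times Y^\circ$. The result is supported on the graph of $f$, which is compact. By the Künneth formula it defines a class $c\in H^0(P\otimes^LP')$.

The diagonal is the kernel of the identity. So the endomorphism of $P$ defined by $c$ and the pairing is $f^*$. Its trace is the image of $c$ under the pairing, that is,
$$L(f,Y)=\int_{Y^\circ}(f,1)^*[\Delta]=\sum_\Phi\iota_\Phi(Y).\tag{7.1}$$
Here $\Phi$ runs over the connected components of the fixed locus, and $\iota_\Phi(Y)$ is the integral of the part of the class supported on $\Phi$. Each $\Phi$ is compact and is a closed analytic subspace of $Y^\circ$, so it is proper. A transversal fixed point contributes $1$.

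**Step 2: passing to a divisor.** Let $Y$ be smooth, and let $D\subset Y$ be a smooth divisor with $f^{-1}D=D$. At a fixed point $x\in D$, put $\mu_D(x)=(f^*z/z)(x)$, where $z$ is a local equation of $D$. Let $\Phi$ be a union of components of the fixed locus. Suppose that $\Phi\subset D$ and that $\mu_D-1$ has no zero on $\Phi$. We claim that
$$\iota_\Phi(Y)=\iota_\Phi(D).\tag{7.2}$$

Work inside the interiors. Blow up $D\times D$ in $Y\times Y$, and remove the strict transforms of $Y\times D$ and of $\Delta$. Call the result $b:B\to Y\times Y$. Let $i:B_0\to B$ be the exceptional divisor, and $b_0:B_0\to D\times D$ its smooth projection.

Local coordinates $(x,z)$ on $Y$ give coordinates $(x_1,x_2,z_2,u)$ on $B$, with $z_1=uz_2$. The preimage of $\Delta$ is given by $x_1=x_2$ and $(u-1)z_2=0$. The locus $x_1=x_2$, $u=1$ has been removed. So $b$ is transversal to $\Delta$, with preimage $b_0^{-1}\Delta_D$. Hence
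$$b^*[\Delta]=i_*b_0^*[\Delta_D].$$

Near $\Phi$, the map $(f,1)$ lifts to $B$, with $u=f^*z/z$. The lift is transversal to $B_0$, with preimage $D$. Pulling back the last identity and integrating gives (7.2).

**Step 3: the general case.** We may assume $Y$ is reduced, and we use induction on its dimension. Let $S$ now denote the reduced singular locus, with ideal $\mathcal I$. Then $f^{-1}S=S$, and the theorem holds for $S$.

Apply Temkin's principalization, which is functorial for étale maps of quasi-compact analytic spaces [Te, §1.1]. It gives a proper map $\widetilde Y\to Y$, an isomorphism outside $S$, such that $\widetilde Y$ is smooth and $\mathcal I\mathcal O_{\widetilde Y}$ defines a divisor with normal crossings support. Blow up the strata of this divisor in order of increasing dimension, and group the resulting boundary components by the codimension of the stratum they come from.

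Both operations commute with étale maps. So $f$ lifts to an étale endomorphism $\tilde f$ of the resulting space, still called $\widetilde Y$. The boundary is a union of smooth transversal divisors $D_j$ with $\tilde f^{-1}D_j=D_j$. By properness, $\tilde f$ maps each $D_I=\bigcap_{j\in I}D_j$ into its interior, including $D_\emptyset=\widetilde Y$. Excision and Mayer–Vietoris give
$$L(f,Y)-L(f,S)=\sum_I(-1)^{|I|}L(\tilde f,D_I).\tag{7.3}$$

Apply (7.1) to each term. A fixed point outside $S$ contributes $1$. Every other component $\Phi$ of the fixed locus of $\tilde f$ lies over a fixed point $x\in S$. We show that its total contribution is zero.

Choose $y\in\Phi(\mathbb C_p)$. The fibre at $y$ of the line bundle $\mathcal I\mathcal O_{\widetilde Y}$ is an equivariant quotient of $\mathcal I_x/\mathfrak m_x\mathcal I_x$. By Artin–Rees, the latter is a subquotient of $\mathfrak m_x/\mathfrak m_x^k$ for some $k$. So the eigenvalue on this fibre is a nonempty product of cotangent eigenvalues, and it is not $1$. It is also a product of powers of the numbers $\mu_{D_j}(y)$. Hence $\mu_{D_j}(y)\ne1$ for some $D_j$ through $y$.

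The function $\mu_{D_j}$ is locally constant on the proper space $\Phi\cap D_j$. Where it differs from $1$, the function $\tilde f^*z-z$ is a unit times $z$, so $\Phi$ is locally contained in $D_j$. Since $\Phi$ is connected, $\Phi\subset D_j$ and $\mu_{D_j}\ne1$ throughout $\Phi$.

By (7.2), for each $I$ not containing $j$, the contributions of $\Phi$ to the terms $I$ and $I\cup\{j\}$ in (7.3) cancel. ∎

## 8. Proof of Theorem B

### 8.1. Frobenius pullback

Let $\mathcal C$ be the category of isocrystals on $Z$ with coefficients in $\overline K$. By [OS, §7.2], it is the category of flat bundles on $\mathcal Z_{\overline K}$ that have, over some finite extension $L/K$, a coherent $\nabla$-stable lattice whose reduction has nilpotent $p$-curvature.

This category is closed under subquotients and internal Hom. It is also closed under extensions. Indeed, let $E$ be an extension of $E''$ by $E'$, with such lattices $\mathcal E''$ and $\mathcal E'$. Choose any coherent lattice $\mathcal E_0\subset E$ with image $\mathcal E''$. For large $n$, the lattice $\mathcal E_0+p^{-n}\mathcal E'$ is $\nabla$-stable and is an extension of $\mathcal E''$ by $p^{-n}\mathcal E'$.

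The next lemma is a form of Berthelot's Frobenius descent [Bt]. Inverting $p$ is essential: the Verschiebung on the formal stack of crystals is not a monomorphism.

**Lemma 8.** *The exact functor $F^*:\mathcal C\to\mathcal C$ is bijective on $\mathrm{Hom}$ and $\mathrm{Ext}^1$, and preserves irreducibility.*

*Proof.* On a small affine formal open, choose étale coordinates $t_i$ that are units, and lift $F$ by $t_i\mapsto t_i^q$. Put $\theta_i=\nabla(t_i\partial_{t_i})$. A lattice gives a Banach norm on the sections of $E$ with $\|\theta_i\|\le1$. We have
$$F^*E=\bigoplus_{0\le a_i<q}t^aE,$$
and $\theta_i$ acts on $t^aE$ as $a_i+q\theta_i$.

If $a_i\neq0$, this operator is invertible. So the summands with $a\ne0$ have acyclic de Rham complexes, and the summand with $a=0$ gives the de Rham complex of $E$. By Mayer–Vietoris, $F^*$ is an isomorphism on cohomology. Applying this to internal Hom proves the first assertion.

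The discs $|T-a|\le|q|$, for $0\le a<q$, are disjoint. Their union is the Weierstrass domain $|\prod_a(T-a)|\le|q!|$. So the characteristic function of each disc is a uniform limit of polynomials on this union. Hence the projections onto the summands $t^aE$ are limits of polynomials in the $\theta_i$.

A flat subbundle $N\subset F^*E$ is closed, and is stable under the $\theta_i$ and the $t_i^{\pm1}$. It follows that $N=F^*(N\cap E)$. The local subbundles $N\cap E$ glue, since the Taylor isomorphism between two lifts of $F$ respects pullbacks of flat subbundles. By GAGA, $N$ comes from a flat subbundle of $E$. ∎

### 8.2. A tube containing the image of Frobenius

We use the following results of Simpson and Langer [Si, Ln1, Ln2].

* Gieseker semistable sheaves with integrable connection on $\mathcal Z/W$, with the Hilbert polynomial of $\mathcal O^r$, form a stack $[P/G]$, where $G$ is a general linear group. It has a quasi-projective GIT quotient $M=P/\!/G$ over $W$.
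* The points of $M(\overline K)$ are the semisimple rank $r$ flat bundles.
* Langton's theorem holds: a flat bundle with a $\nabla$-stable lattice has one with semistable reduction.
* The locus $\mathcal N\subset M_{\mathbb F_q}$ of nilpotent $p$-curvature is proper, being a fibre of the Hodge–Hitchin morphism.

Let $h:P_{\mathbb F_q}\to\mathbb A^b$ be given by the coefficients of the characteristic polynomial of the $p$-curvature. Set-theoretically, the preimage of $\mathcal N$ is $h^{-1}(0)$.

For $\lambda\in p^{\mathbb Q}$ with $|p|\le\lambda<1$, let $Y_\lambda\subset\widehat M_\eta$ be the closed tube of radius $\lambda$ around $\mathcal N$. Locally it is defined by $|g_i|\le\lambda$, where the $g_i$ lift equations of $\mathcal N$. It is quasi-compact. Since $\mathcal N$ is closed in a projective closure of $M$, whose analytic generic fibre has no boundary,
$$Y_\lambda\subset Y_{\lambda'}^\circ\qquad(\lambda<\lambda').\tag{8.1}$$
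Let $T_\lambda\subset\widehat P_\eta$ be the preimage of $Y_\lambda$. It surjects onto $Y_\lambda$, by the valuative criterion for the universally closed map $[P/G]\to M$. Its classical points give objects of $\mathcal C$.

**Lemma 9.** *Every rank $r$ object $E$ of $\mathcal C$ comes from a point of some $T_\lambda$. There is $\lambda_0<1$, independent of $E$, such that $F^*E$ comes from a point of $T_{\lambda_0}$.*

*Proof.* The characteristic polynomial of the $p$-curvature modulo $p$ does not depend on the lattice. To see this, localize at the generic point of the special fibre. Two lattices there have bases $(e_j)$ and $(\varpi^{c_j}e_j)$, with $\varpi$ a uniformizer of $L$. The matrices of the operators $\nabla(\partial_{t_i})^p$ on these bases are conjugate by one constant diagonal matrix.

Langton's theorem now gives a point of $P(\mathcal O_L)$ representing $E$ and reducing into $h^{-1}(0)$. This proves the first assertion.

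The pullback under $F$ of a lattice has zero $p$-curvature modulo $p$. So a point $y\in P(\mathcal O_L)$ representing $F^*E$ satisfies $h(y)=0$ in $\mathcal O_L/p$. By the Nullstellensatz and quasi-compactness, there is one exponent $e$ such that all $g_i^e$ lie in the ideal generated by $h$. Take $\lambda_0=|p|^{1/e}$. ∎

Fix $\lambda$ with $\lambda_0<\lambda<1$. Put $Y=Y_\lambda$ and $T=T_\lambda$, and let $\pi:T\to Y$ be the projection.

**Lemma 10.** *Frobenius pullback induces a morphism $V:Y\to Y_{\lambda_0}$.*

*Proof.* On a formal model of $T$, the universal connection is a flat family of crystals. Its Frobenius pullback [OS, §7.1] gives a $\widehat G$-invariant morphism $v:T\to M_K^{\rm an}$. It lands in $Y_{\lambda_0}$, by Lemma 9 and the density of classical points.

By exactness, the semisimplification of $F^*E$ depends only on that of $E$. So the two maps $T\times_YT\rightrightarrows M_K^{\rm an}$ agree on classical points, hence on all points. Since $\pi$ is a surjection of compact Hausdorff spaces, $v=V\circ\pi$ for a continuous map $V$. To show that $V$ is analytic, it suffices to show that invariant functions descend along $\pi$ over rational subdomains of affine formal charts of $M$.

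Such a subdomain has ring $\widehat A[1/p]$, where $A$ is a flat $W$-algebra of finite type over a chart of $M$, and $\mathrm{Spec}\,A_K$ is open in $M_K$. Its preimage has ring $\widehat B[1/p]$, where $B$ is the ring of $P\times_M\mathrm{Spec}\,A$ modulo $p$-torsion. By geometric reductivity [Al], $B^G$ is finite over $A$ and equals $A$ after inverting $p$.

By van der Kallen [vdK], $H^1(G,B)$ is a finite $B^G$-module. So its $p$-power torsion has bounded exponent. Passing to the limit in
$$0\to B^G/p^n\to(B/p^n)^G\to H^1(G,B)[p^n]\to0$$
gives $\widehat B^{\widehat G}=\widehat{B^G}$. Thus the invariants of $\widehat B[1/p]$ are $\widehat A[1/p]$. ∎

### 8.3. Local structure

**Lemma 11.** *The morphism $V$ is étale. For every $m\ge1$, all fixed points of $V^m$ are non-resonant and defined over $\overline K$.*

*Proof.* Let $x\in Y(\overline K)$ correspond to the semisimple bundle $E$. Let $\mathrm{Def}_E$ be its deformation functor on Artin local $\overline K$-algebras, with hull $\mathcal R$. Luna's slice theorem gives
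$$\widehat{\mathcal O}_{M,x}=\mathcal R^{\mathrm{Aut}(E)}.$$
Since $\mathrm{Aut}(E)$ is connected, this is the ring of functions on the functor $\mathrm{Def}_E$.

By Lemma 8, $F^*E$ is semisimple. Moreover, $F^*$ is an equivalence from iterated extensions of constituents of $E$ to iterated extensions of constituents of $F^*E$. A deformation over $A$ is such an extension with a flat $A$-module structure and an identification of its reduction. Hence $F^*$ induces an isomorphism $\mathrm{Def}_E\cong\mathrm{Def}_{F^*E}$.

Every deformation of $E$ comes from an $A$-point of $T$, by Lemma 9 and the smoothness of $P\to[P/G]$. So this isomorphism induces the map given by $V$ on completed local rings. Therefore $V$ is étale.

Now suppose $V^mx=x$. It suffices to prove non-resonance for a power of $V^m$. We may thus assume that $F^{m*}$ fixes each constituent of $E$. Each constituent then has a Frobenius structure, which can be scaled to be pure of weight $0$ [AE]. The tangent space $H^1(Z,\mathcal End\,E)$ of $\mathrm{Def}_E$ is then pure of weight $1$ [Ke]. Both facts are recalled in [OS, §6.4], and are used in [OS, §8] for irreducible $E$.

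The Frobenius automorphism of $\mathrm{Def}_E$ lifts to an automorphism of $\mathcal R$, which restricts to $V^{m*}$ on $\widehat{\mathcal O}_{M,x}$. By Chevalley's lemma, the ideals $\mathfrak m_{\mathcal R}^j\cap\widehat{\mathcal O}_{M,x}$ define the $\mathfrak m_x$-adic topology. So every eigenvalue on $\mathfrak m_x/\mathfrak m_x^2$ occurs on some $\mathfrak m_{\mathcal R}^j/\mathfrak m_{\mathcal R}^{j+1}$ with $j\ge1$. It is therefore algebraic, with complex absolute values $q^{mj/2}>1$. No nonempty product of such numbers is $1$.

Finally, the fixed locus is a quasi-compact rigid space over $K$ whose classical points are isolated. So it is finite and has no further $\mathbb C_p$-points. ∎

### 8.4. Conclusion

The reducible locus $Y'$ is a closed analytic subset of $Y$. By Lemma 8, $V^{-1}Y'=Y'$, so $V$ is étale on $Y'$ with its reduced structure. By (8.1) and Lemmas 10 and 11, Theorem 7 applies to $V^m$ on both $Y$ and $Y'$.

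By Lemma 9, every irreducible isocrystal with $F^{m*}E\cong E$ gives a point of $Y$. Hence
$$N_m(Z,r)=L(V^m,Y)-L(V^m,Y'),$$
which is the formula in Theorem B. The series $\exp\sum N_m(Z,r)t^m/m$ lies in $\mathbb Q[[t]]\cap\mathbb Q_\ell(t)$, so it lies in $\mathbb Q(t)$. ∎
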